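\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prim}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title{On the number of convex lattice polygons in a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain an asymptotic equivalent for the number of convex lattice polygons
in a large square, and more generally in the $n$-th dilate of any convex
polygon. For an arbitrary planar convex body, the logarithm of this number is
determined up to $O(n^{1/6}\log^2 n)$. The formulas contain a term governed by
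the zeros of the zeta function. For a disc, a further correction of size
$n^{2/15+o(1)}$ appears.
\end{abstract}

A convex lattice polygon is the convex hull of a finite nonempty subset of
$\Z^2$. Given a convex body $K\subset\R^2$ and a real number $n>0$, let
$N_K(n)$ be the number of convex lattice polygons contained in $nK$. Points and
segments are included, but there are only $O(n^4)$ of them. Our subject is the
behaviour of $N_K(n)$ for large $n$.

Vershik asked for this number when $K$ is the square $[-1,1]^2$. The first
order of its logarithm comes from the work of B\'ar\'any~\cite{Ba95},
Vershik~\cite{Ve} and Sinai~\cite{Si} on open convex chains. In 1997,
B\'ar\'any~\cite{Ba97} treated every convex body and proved that
\[
 \log N_K(n)=(c(K)+o(1))\,n^{2/3},\qquad
 c(K)=3\Big(\frac\kappa4\Big)^{1/3}\max_{Q\subset K}\Omega(Q),\qquad
 \kappa=\frac{\zeta(3)}{\zeta(2)},
\]
where $Q$ is convex and $\Omega$ is the affine perimeter. A large deviation
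principle at the same scale is due to Vershik and Zeitouni~\cite{VZ}.

For open chains much more is known. Bogachev and Zarbaliev~\cite{BZ} proved a
local limit theorem for Sinai's probabilistic model. Bodini, Duchon, Jacquot
and Mutafchiev~\cite{BDJM} and Bureaux and Enriquez~\cite{BE} obtained
asymptotic equivalents involving the zeros of $\zeta$, and the latter authors
deduced a criterion for the Riemann Hypothesis. Recently, Bodini and
Buffi\`ere~\cite{BB} found an equivalent for the number of zonotopes inscribed
in a cube. They list the count of general polygons as open, the obstacle being
the way the chains are joined. We solve this problem in every polygonal
container.

\begin{theorem}\label{thm:polygon}
Let $K$ be a convex polygon. As $n\to\infty$,
\begin{equation}\label{eq:polygon}
 N_K(n)\sim D_K\,n^{-k/3}\exp\big[c(K)n^{2/3}+J_K(n^{-1/3})\big],
\end{equation}
where $J_K$ is the contour integral \eqref{eq:J}, and the integer $k\ge3$ and
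the constant $D_K>0$ are given by \eqref{eq:D}. If the sides of $K$ have
rational slopes, then
\begin{equation}\label{eq:rational}
 N_K(n)\sim C_K\,n^{\alpha_K}\exp\big[c(K)n^{2/3}+I_K(n^{-1/3})\big],
\end{equation}
where $I_K$ is the sum \eqref{eq:I} over the non-trivial zeros of $\zeta$, and
$C_K,\alpha_K$ are given by \eqref{eq:Calpha}. In particular, the number of
convex lattice polygons in $[-n,n]^2$ is asymptotic to
\begin{equation}\label{eq:square}
 \frac{e^{-8\zeta'(-1)}}{128\sqrt3\,(2\pi)^{8/3}\kappa^{8/9}\,n^{10/9}}
 \exp\Big[12\kappa^{1/3}n^{2/3}
 +4\sum_\rho\operatorname*{Res}_{s=\rho}
 \frac{\Gamma(s)\zeta(s+1)\zeta(s-1)}{\zeta(s)}\Big(\frac n\kappa\Big)^{s/3}\Big].
\end{equation}
\end{theorem}

The function $J_K$ is defined for every convex body and always satisfies
$J_K(n^{-1/3})=o(n^{1/3})$. Put
\[
 E_K(n)=\log N_K(n)-c(K)n^{2/3}-J_K(n^{-1/3}).
\]
Call $K$ \emph{elliptic} if its radius of curvature $r_K$ is a positive $C^2$
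function of the tangent direction and $f=r_K^{-1/3}$ satisfies $f''+f>0$. Discs
and ellipses are examples.

\begin{theorem}\label{thm:body}
\begin{enumerate}[(i)]
\item For every convex body, $E_K(n)=O(n^{1/6}\log^2n)$. In particular,
$\log N_K(n)=c(K)n^{2/3}+o(n^{1/3})$.
\item If $K$ is elliptic, then $n^{2/15}\ll -E_K(n)\ll n^{2/15}\log^3n$ for
large $n$.
\end{enumerate}
\end{theorem}

Both theorems are unconditional. The true size of the error in B\'ar\'any's
formula is then a question about $\zeta$.

\begin{theorem}\label{thm:rh}
The Riemann Hypothesis implies that every convex body satisfies
\begin{equation}\label{eq:H}
 \log N_K(n)=c(K)n^{2/3}+O(n^{1/6+\epsilon})\qquad\text{for all }\epsilon>0 .
\end{equation}
Conversely, \eqref{eq:H} for the square $[-1,1]^2$ implies the Riemann
Hypothesis.
\end{theorem}

The method is that of Bureaux and Enriquez~\cite{BE}: Sinai's model, an exact
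Mellin integral for its partition function, and a local limit theorem. We add
two things. First, the linear energy of~\cite{BE} is replaced by a convex one
adapted to $K$, so that a single model describes the whole boundary and the
container enters through an explicit weight. Second, for curved containers, we
prove the local limit theorem in narrow sectors and control the arithmetic
errors of these sectors in mean square.

Some ingredients have counterparts elsewhere. The variational problem that
selects the energy is a form of Petty's geominimal surface area~\cite{Pe}.
Cutting a polygon at its contact points with a circumscribed polygon goes back
to~\cite{Ba95}, and Morin~\cite{Mo} used it to obtain sharp asymptotics for
random points in convex position. For $m$ random points in a disc, Hilhorst,
Calka and Schehr~\cite{HCS} predicted a correction of order $m^{1/5}$. Our
exponent $2/15$ corresponds to $m=n^{2/3}$.

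\section{A Boltzmann model for closed polygons}

Let $\Prim$ be the set of all primitive vectors of $\Z^2$. Orient a convex
lattice polygon $P$ counterclockwise, and let $\omega_P(v)$ be the lattice
length of its edge of direction $v\in\Prim$, or $0$ if there is no such edge.
Up to translation, polygons correspond in this way bijectively to the finitely
supported functions $\omega:\Prim\to\Z_+$ with $\sum_v\omega(v)v=0$.

Write $e_\theta=(\cos\theta,\sin\theta)$ and
$u_\theta=(\sin\theta,-\cos\theta)$. For a compact convex set $Q$, let
$h_Q(\theta)=\max_{x\in Q}x\cdot u_\theta$. The measure $S_Q=h_Q''+h_Q$ is the
distribution of the length of $\partial Q$ according to the tangent direction.

``Homogeneous'' will mean positively homogeneous of degree one, and for such a
function we write $f(\theta)=f(e_\theta)$. It is convex if and only if
$\lambda_f=f''+f$ is a nonnegative measure. Every nonnegative measure on the
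circle that annihilates $\cos$ and $\sin$ is of the form $\lambda_f$, and also
of the form $S_Q$. For a difference $f$ of convex homogeneous functions,
integration by parts gives
\begin{equation}\label{eq:L}
 L_f(Q):=\int f\,dS_Q=\int h_Q\,d\lambda_f .
\end{equation}
For a lattice polygon, $L_f(P)=\sum_v\omega_P(v)f(v)$. A \emph{gauge} is a
convex homogeneous function that is positive away from $0$. Implied constants
may depend on $K$.

\subsection{Choice of the energy}

\begin{lemma}\label{lem:gauge}
The functional $\Phi(g)=L_g(K)+\kappa\int_0^{2\pi}g^{-2}d\theta$ has a unique
minimizer $g$ among gauges, and $\Phi(g)=c(K)$. Put $\lambda=\lambda_g$ and
$r=2\kappa g^{-3}$. There is a convex body $K_0\subset K$ with
$S_{K_0}=r\,d\theta$ and $h_{K_0}=h_K$ on the support of $\lambda$.
\end{lemma}

\begin{proof}
Since $K$ contains a disc, \eqref{eq:L} gives
$L_g(K)\gg\int g\,d\theta\ge2\max_\theta g(\theta)$. A minimizing sequence is
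thus uniformly Lipschitz, and a subsequence converges to some $g\ge0$. Fatou's
lemma gives $\int g^{-2}<\infty$, which forces the Lipschitz function $g$ to be
positive on the circle. So $g$ is a minimizer. It is unique by strict
convexity.

For convex homogeneous $f$ and small $t>0$, the function $g+tf$ is a gauge.
Differentiating at $t=0$, we find
\begin{equation}\label{eq:euler}
 L_f(K)\ge\int fr\,d\theta .
\end{equation}
Equality holds for linear $f$ and for $f=g$, since both signs of $t$ are then
allowed. Linear $f$ give $\int e_\theta r\,d\theta=0$, so that
$r\,d\theta=S_{K_0}$ for a convex body $K_0$.

Translate $K_0$ so as to maximize $\mu=\min_\theta(h_K-h_{K_0})$. Then $0$ is a
convex combination of the vectors $u_\theta$ at which the minimum is attained,
since otherwise a small translation would increase $\mu$. The coefficients form
a probability measure $\lambda_f$ with $f$ convex, and
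$\mu=L_f(K)-L_f(K_0)\ge0$ by \eqref{eq:euler}. Hence $K_0\subset K$. Equality
for $f=g$ reads $\int(h_K-h_{K_0})\,d\lambda=0$, which gives the statement on
the support.

Finally, let $Q\subset K$ be convex, and let $r_Q$ be the density of the
absolutely continuous part of $S_Q$. By \eqref{eq:L} and the inequality of
arithmetic and geometric means,
\[
 \Phi(g)\ge\int(g\,r_Q+\kappa g^{-2})\,d\theta
 \ge3(\kappa/4)^{1/3}\int r_Q^{2/3}d\theta=3(\kappa/4)^{1/3}\Omega(Q),
\]
with equality for $Q=K_0$.
\end{proof}

We keep the notation $g,\lambda,r,K_0$ of this lemma. The point of
$\partial K_0$ with tangent direction $\theta$ is denoted by $x(\theta)$, so
that $x'(\theta)=r(\theta)e_\theta$.

\subsection{The model and the plan of the proofs}

For $\beta>0$, let the variables $\omega(v)$, $v\in\Prim$, be independent with
$\PP[\omega(v)\ge j]=e^{-j\beta g(v)}$ for $j\ge0$. Almost surely $\omega$ has
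finite support, and
\[
 \PP(\omega)=\frac1{Z(\beta)}\exp\Big(-\beta\sum_v\omega(v)g(v)\Big),\qquad
 Z(\beta)=\prod_{v\in\Prim}\big(1-e^{-\beta g(v)}\big)^{-1}.
\]
We take $\beta=n^{-1/3}$ and write $R=1/\beta$. By \eqref{eq:L}, every polygon
satisfies $L_g(P)=nL_g(K)-\int(nh_K-h_P)\,d\lambda$. Summing the identity
$1=Z(\beta)\PP(\omega_P)e^{\beta L_g(P)}$ over $P\subset nK$, we obtain
\begin{equation}\label{eq:link}
 N_K(n)=Z(\beta)\,e^{n^{2/3}L_g(K)}\,W,\qquad
 W=\sum_{P\subset nK}\PP(\omega_P)\exp\Big(-\beta\int(nh_K-h_P)\,d\lambda\Big).
\end{equation}
The zeros of $\zeta$ enter through $Z$, and the joining of the chains and the
effect of the container through $W$. We study the two factors separately.

\subsection{The Mellin integral}

For a difference $f$ of convex homogeneous functions, set
\[
 \chi_f(s)=\sum_{v\in\Z^2\setminus\{0\}}\frac{f(v)}{g(v)^{s+1}}\quad(\Re s>2),
 \qquad \chi=\chi_g,\qquad
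 F(s)=\frac{\Gamma(s)\zeta(s+1)\chi(s)}{\zeta(s)} .
\]
We write $\int_{(a)}$ for an integral upwards along the line $\Re s=a$. The
following computation is that of \cite[Section~1.2]{BE}, with a gauge in place
of a linear form.

\begin{lemma}\label{lem:mellin}
For all $\beta>0$,
\[
 \log Z(\beta)=\frac1{2\pi i}\int_{(3)}\frac{F(s)}{\beta^s}\,ds,\qquad
 \EE\sum_v\omega(v)f(v)=\frac1{2\pi i}\int_{(3)}
 \frac{\Gamma(s+1)\zeta(s+1)\chi_f(s)}{\zeta(s)\,\beta^{s+1}}\,ds .
\]
\end{lemma}

\begin{proof}
The left-hand sides are the sums of $j^{-1}e^{-j\beta g(v)}$ and of
$f(v)e^{-j\beta g(v)}$ over $v\in\Prim$ and $j\ge1$. Express each exponential
as an inverse Mellin transform of $\Gamma$, and exchange sums and integrals by
absolute convergence. Since $fg^{-s-1}$ has degree $-s$, its sum over $\Prim$
is $\chi_f(s)/\zeta(s)$.
\end{proof}

\section{Analysis of the model}

\subsection{The partition function}

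By Lemma~\ref{lem:zeta} of the Appendix, $\chi_f$ continues to $\Re s>0$ with
polynomial growth. Its only possible pole there is a simple one at $s=2$, with
residue $\int fg^{-3}d\theta$. We may therefore define
\begin{equation}\label{eq:J}
 J_K(\beta)=\frac1{2\pi i}\int_{(3/2)}F(s)\beta^{-s}\,ds .
\end{equation}

\begin{lemma}\label{lem:Z}
We have $\log Z(\beta)=\kappa\beta^{-2}\int g^{-2}d\theta+J_K(\beta)$. As
$\beta\to0$,
\[
 J_K(\beta)=o(\beta^{-1}),\qquad
 \EE\sum_v\omega(v)f(v)=\beta^{-3}L_f(K_0)+o(\beta^{-2}).
\]
Under the Riemann Hypothesis, $J_K(\beta)=O(\beta^{-1/2-\epsilon})$ for all
$\epsilon>0$.
\end{lemma}

\begin{proof}
On $\Re s\ge1$, the function $1/\zeta(s)$ is holomorphic and
$O(\log(2+|\Im s|))$ \cite[\S3.11]{Ti}. As $\Gamma$ decays exponentially, both
integrals of Lemma~\ref{lem:mellin} can be moved to $\Re s=1$. The residues at
$s=2$ are the stated main terms. The remaining integrals are $o(\beta^{-1})$
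and $o(\beta^{-2})$ by the Riemann--Lebesgue lemma. Under the Riemann
Hypothesis, $1/\zeta$ has polynomial growth on $\Re s\ge\frac12+\epsilon$
\cite[\S14.2]{Ti}, and we move \eqref{eq:J} to the boundary of this
half-plane.
\end{proof}

Combining this with \eqref{eq:link} and Lemma~\ref{lem:gauge} gives the exact
formula
\begin{equation}\label{eq:exact}
 N_K(n)=W\exp\big[c(K)n^{2/3}+J_K(n^{-1/3})\big],
 \qquad\text{that is,}\qquad E_K(n)=\log W .
\end{equation}

To extract the zeros, we use, as in \cite{BE}, a theorem of Valiron
\cite[Theorem~9.7]{Ti}: there are $A>0$ and heights $H_j\in(j,j+1)$ such that,
for large $j$, $|\zeta(s)|>H_j^{-A}$ when $|\Im s|=H_j$ and $-1\le\Re s\le2$.

\begin{lemma}\label{lem:expansion}
Suppose that $\lambda$ is carried by finitely many directions of rational
slope. Then the limit
\begin{equation}\label{eq:I}
 I_K(\beta)=\lim_{j\to\infty}\sum_{|\Im\rho|<H_j}
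 \operatorname*{Res}_{s=\rho}F(s)\beta^{-s},
\end{equation}
taken over the non-trivial zeros $\rho$ of $\zeta$, exists, and as $\beta\to0$,
\[
 J_K(\beta)=I_K(\beta)+2\chi(0)\log(2\pi\beta)-2\chi'(0)+O(\beta^{1/2}).
\]
\end{lemma}

\begin{proof}
Integrate $F(s)\beta^{-s}$ around the rectangle
$-\frac12\le\Re s\le\frac32$, $|\Im s|\le H_j$. By Lemma~\ref{lem:zeta}(ii),
the horizontal sides contribute $o(1)$ as $j\to\infty$. The line
$\Re s=-\frac12$, where $1/\zeta$ is bounded, contributes $O(\beta^{1/2})$. The
only pole inside, other than the zeros, is $s=0$. There
$\Gamma(s)\zeta(s+1)=s^{-2}+O(1)$ and
$1/\zeta(s)=-2+2s\log(2\pi)+O(s^2)$, which gives the residue.
\end{proof}

\subsection{Chains in a sector}

Let $\cC$ be the sector of directions $[\theta_0,\theta_0+\delta)$, where
$R^{-1/2}\le\delta<\pi$. Define
\[
 Tx=(x\cdot e_{\theta_0},\ \delta^{-1}x\cdot u_{\theta_0}),\qquad
 |x|_\cC=|Tx|,\qquad q=\min_{v\in\Z^2\setminus\{0\}}|v|_\cC,
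\]
and put $\nu=R^2\delta$ and $\sigma=R^2\delta^{1/2}$. Then $|x|_\cC\asymp|x|$
on $\cC$, and $1\ll q\ll\delta^{-1/2}$ by Minkowski's theorem. For a subsector
$\cC'\subset\cC$, let $X_{\cC'}=\sum_{v\in\Prim\cap\cC'}\omega(v)v$. We write
$Y=T(X_\cC-\EE X_\cC)/\sigma$.

In this subsection only, $g$ may be any convex homogeneous function with
$B^{-1}|x|\le g(x)\le B|x|$ on $\cC$. All estimates hold as $R\to\infty$,
uniformly in $\cC$ and $g$ for fixed $B$.

\begin{lemma}\label{lem:moments}
For every subsector $\cC'$,
\begin{equation}\label{eq:mean}
 \Big|\EE X_{\cC'}-2\kappa R^3\int_{\cC'}e_\theta\,g^{-3}d\theta\Big|_\cC
 \ll\frac{R^2\log R}{q}.
\end{equation}
The covariance matrix of $Y$ is
$V=\frac{6\kappa}\delta\int_\cC(Te_\theta)(Te_\theta)^{\top}g^{-4}d\theta+o(1)$,
and its eigenvalues are $\asymp1$.
\end{lemma}

\begin{proof}
Let $U$ be a convex subset of $\{|x|_\cC\le t\}$, of area $|U|$. In a basis of
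$\Z^2$ that is reduced for $|\cdot|_\cC$, the points of $U$ have coordinates
$O(t/q)$. So $U$ contains $|U|+O(t/q)$ nonzero lattice points. (For $t<q$ it
contains none, and $|U|\ll t^2/q^2$.) Applying this to $U/d$ for $d\le t/q$, we
get by M\"obius inversion
\begin{equation}\label{eq:count}
 \#(U\cap\Prim)=\frac{|U|}{\zeta(2)}+O\Big(\frac tq\log(2+t)\Big).
\end{equation}
For a unit vector $\xi$, put $\ell(x)=\xi\cdot Tx$. Then
\[
 \ell(v)\,\EE\omega(v)=R\,\frac{\ell(v)}{g(v)}\,b_1(\beta g(v)),\qquad
 \ell(v)^2\operatorname{Var}\omega(v)=R^2\frac{\ell(v)^2}{g(v)^2}\,b_2(\beta g(v)),
\]
where $b_1(t)=t/(e^t-1)$ and $b_2(t)=t^2e^t/(e^t-1)^2$ decrease from $1$ to $0$
and decay exponentially. The ratio $\ell/g$ is bounded on $\cC$. Slicing both
factors along their level sets writes each expression as a superposition of
indicators of the convex sets
$\cC'\cap\{g\le Rt\}\cap\{\pm\ell\ge yg\}$, with $t,y>0$.

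By \eqref{eq:count}, the two sums over $\Prim\cap\cC'$ therefore equal
$1/\zeta(2)$ times the corresponding integrals, with errors $O(R^2q^{-1}\log R)$
and $O(R^3\log R)=o(\sigma^2)$. The integrals are computed in polar coordinates
from $\int_0^\infty tb_1\,dt=2\zeta(3)$ and $\int_0^\infty tb_2\,dt=6\zeta(3)$.
Finally,
$\delta^{-1}\int_0^\delta(\xi_1\cos\phi-\xi_2\delta^{-1}\sin\phi)^2d\phi\asymp1$
uniformly for $0<\delta\le\pi$, by compactness.
\end{proof}

Let $\varphi_V$ denote the centred Gaussian density with covariance $V$.

\begin{lemma}\label{lem:llt}
For $x\in\Z^2$, write $y=T(x-\EE X_\cC)/\sigma$. Uniformly in $x$:
\begin{enumerate}[(i)]
\item $\delta\sigma^2\,\PP[X_\cC=x]=\varphi_V(y)+o(1)$.
\item $\delta\sigma^2\,\PP[X_\cC=x]\ll e^{-|y|}$.
\item Let $\log R\le w\le R^{1/3}$ and $|y|\le w$. With probability at least
$e^{-O(w^2)}$, we have both $X_\cC=x$ and
$|X_{\cC'}-\EE X_{\cC'}|_\cC\ll w\sigma$ for all subsectors $\cC'$ of the form
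$[\theta_0,\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi(\xi)=\log\EE e^{\xi\cdot Y}$. Fix a small $\eta_0>0$ and let $\xi$ be
complex with $|\xi|\le\eta_0\sqrt\nu$. Then
$|\xi\cdot Tv|/\sigma\le\beta g(v)/2$ on $\cC$. The third derivative of
$-\log(1-e^{-z})$ is $O((\Re z)^{-3}e^{-\Re z/2})$. Using \eqref{eq:count}, the
third derivatives of $\Psi$ are thus
\begin{equation}\label{eq:third}
 \ll(R/\sigma)^3\sum_{v\in\Prim\cap\cC}e^{-|v|/(4BR)}\ll\nu^{-1/2}.
\end{equation}
Consequently
\begin{equation}\label{eq:Psi}
 \Psi(\xi)=\tfrac12\xi^\top V\xi+O(|\xi|^3\nu^{-1/2}),\qquad
 \nabla\Psi(\xi)=V\xi+O(|\xi|^2\nu^{-1/2}).
\end{equation}

(i) Apply Fourier inversion on $t\in[-\pi,\pi]^2$, with $t=T^\top\xi/\sigma$.
The region $|\xi|\le\eta_0\sqrt\nu$ lies inside this square, because
$R\delta\to\infty$. By \eqref{eq:Psi}, the integrand there is dominated by a
fixed Gaussian if $\eta_0$ is small, and the region contributes
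$(\varphi_V(y)+o(1))/(\delta\sigma^2)$. Since $\nu\ge R^{3/2}$, it is enough to
show that $|\EE e^{it\cdot X_\cC}|\le e^{-c\nu}$ on the rest of the square, for
some $c>0$.

Let $U=\cC\cap\{|x|\le R\}$. A geometric variable of ratio $a$ has
$|\EE e^{i\tau\omega}|^{-2}=1+4a(1-a)^{-2}\sin^2(\tau/2)$, and $a\ge e^{-B}$
for $v\in U$. So it suffices to prove
\begin{equation}\label{eq:sines}
 \sum_{v\in\Prim\cap U}\sin^2(t\cdot v/2)\gg\nu .
\end{equation}
The convex set $TU$ has area $R^2/2$ and diameter $O(R)$, so it contains a disc
of radius $\gg R$. Hence there is a fixed $\eta\in(0,1)$ such that
$U'=U\cap(U-v_0)$ has area $\gg\nu$ whenever $|v_0|_\cC\le2\eta R$.

Choose a point $x_0$ with $|x_0|_\cC=\eta R$ and
$t\cdot x_0=\eta R|\xi|/\sigma\ge\eta\eta_0$. Follow the segment $[0,x_0]$ by a
nearest-neighbour lattice path at bounded distance. A unit step has $\cC$-norm
$O(1/\delta)=o(R)$. So the path stays in $\{|x|_\cC\le2\eta R\}$ and ends at a
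point with $t\cdot v\ge\eta\eta_0/2$. Each step changes $t\cdot v$ by at most
$\pi$. The first point $v_0$ of the path with $t\cdot v_0\ge\eta\eta_0/2$
therefore has $|\sin(t\cdot v_0/2)|\gg1$.

Apply \eqref{eq:count} to $U'$ and to $U'+v_0$. Since $1/\zeta(2)>1/2$, at
least $(2/\zeta(2)-1)|U'|-O(R\log R)\gg\nu$ lattice points $v\in U'$ have both
$v$ and $v+v_0$ primitive. For each of them,
$|\sin(t\cdot v/2)|+|\sin(t\cdot(v+v_0)/2)|\ge|\sin(t\cdot v_0/2)|$. This
proves \eqref{eq:sines}.

(ii) For real $\xi$ with $|\xi|\le\eta_0\sqrt\nu$, let $\PP_\xi$ be the law
with density $e^{\xi\cdot Y-\Psi(\xi)}$. On $\cC$ this is the same model with
$g(x)$ replaced by $g(x)-R\,\xi\cdot Tx/\sigma$. Hence (i) applies to it, with
$2B$ in place of $B$. Now take $\xi=y/|y|$ (or $\xi=0$ if $y=0$) in the
identity
\begin{equation}\label{eq:tilt}
 \PP[X_\cC=x]=e^{\Psi(\xi)-\xi\cdot y}\,\PP_\xi[X_\cC=x].
\end{equation}

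(iii) Take $\xi=V^{-1}y$. By \eqref{eq:Psi}, the mean of $Y$ under $\PP_\xi$ is
$y+O(w^2\nu^{-1/2})=y+o(1)$, so (i) gives $\PP_\xi[X_\cC=x]\gg R^{-4}$. As
$\Psi\ge0$, identity \eqref{eq:tilt} yields $\PP[X_\cC=x]\ge e^{-B_1w^2}$ for a
constant $B_1$. The vectors $T(X_{\cC'}-\EE X_{\cC'})/\sigma$ form a martingale
in $\theta$. Use Doob's inequality and \eqref{eq:Psi} with $\xi=(\pm w,0)$ and
$(0,\pm w)$. The probability that a coordinate of this martingale ever exceeds
$B_2w$ in absolute value is then at most $4e^{(O(1)-B_2)w^2}$. For a large
constant $B_2$, this is less than $\frac12e^{-B_1w^2}$.
\end{proof}

\section{Proofs of the three theorems}

\subsection{Polygonal containers}\label{ssec:first}

Let $\theta_1,\dots,\theta_m$ be the directions of the sides of $K$ in cyclic
order. Write $e_i=e_{\theta_i}$ and $u_i=u_{\theta_i}$. The body $K_0$ contains
no vertex of $K$, for otherwise $S_{K_0}$ would vanish on an arc. So
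$h_{K_0}<h_K$ away from the $\theta_i$, and
$\lambda=\sum_i\lambda_i\delta_{\theta_i}$. Put
\[
 \cA=\{i:\lambda_i>0\}\ \subset\ \cT=\{i:h_{K_0}(\theta_i)=h_K(\theta_i)\}.
\]
The set $\cA$ has at least three elements, because otherwise $g$ would be
linear on a line through $0$. In particular, the $e_i$ with $i\in\cA$ span
$\R^2$.

Let $\cC_i$ be the sector $[\theta_i,\theta_{i+1})$, let $X_i=X_{\cC_i}$, and
let $\Sigma_i=6\kappa\int_{\cC_i}e_\theta e_\theta^\top g^{-4}d\theta$. Define
\begin{equation}\label{eq:D}
 k=|\cA|,\qquad
 D_K=\prod_{i\in\cA}\lambda_i^{-1}
 \int\prod_{i=1}^m\varphi_{\Sigma_i}(\xi_{i+1}-\xi_i)\,d\xi_1\cdots d\xi_m .
\end{equation}
Here $\xi_i$ ranges over
\begin{itemize}
\item the line $\R e_i$, with its length measure, if $i\in\cA$;
\item the half-plane $\xi_i\cdot u_i\le0$ if $i\in\cT\setminus\cA$;
\item the whole plane if $i\notin\cT$.
\end{itemize}
The expression
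\begin{equation}\label{eq:norm}
 \sum_i|\xi_{i+1}-\xi_i|+\sum_{i\in\cA}|\xi_i\cdot u_i|
\end{equation}
is a norm on $(\R^2)^m$, so $0<D_K<\infty$.

Given a polygon $P$, let $p_i$ be the initial point of its face of direction
$\theta_i$; this face may be a single vertex. The edges with directions in
$\cC_i$ lead from $p_i$ to $p_{i+1}$. Moreover, $P\subset nK$ if and only if
all the gaps $s_i=nh_K(\theta_i)-p_i\cdot u_i$ are nonnegative. By
independence,
\begin{equation}\label{eq:Wpoly}
 W=\sum_{p_1,\dots,p_m\in\Z^2}\ \prod_{i=1}^m
 \PP[X_i=p_{i+1}-p_i]\;\mathbf 1_{s_i\ge0}\;e^{-\beta\lambda_is_i}.
\end{equation}

We first centre this sum. Write
\[
 \EE X_i-n\big(x(\theta_{i+1})-x(\theta_i)\big)=\tau_ie_i+\tau_i'e_{i+1}.
\]
Let $f_i$ be the continuous function that is linear on each sector, equals $1$
at $e_i$ and vanishes at the other $e_j$. Lemma~\ref{lem:Z} applied to $f_i$
gives $\tau_i+\tau_{i-1}'=o(R^2)$. The points $o_i=nx(\theta_i)-\tau_ie_i$
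therefore satisfy
\[
 o_i\cdot u_i=nh_{K_0}(\theta_i),\qquad o_{i+1}-o_i=\EE X_i+o(R^2).
\]

Put $\xi_i=(p_i-o_i)/R^2$. By Lemmas~\ref{lem:moments} and~\ref{lem:llt},
\[
 R^4\,\PP[X_i=p_{i+1}-p_i]=\varphi_{\Sigma_i}(\xi_{i+1}-\xi_i)+o(1),
\]
and the left-hand side is $O(e^{-c|\xi_{i+1}-\xi_i|})$ for some $c>0$.

For $i\in\cA$, use the coordinates $t_i=\xi_i\cdot e_i$ and $y_i=s_i/R$, so
that $\xi_i=t_ie_i-y_iu_i/R$. In these coordinates $p_i$ runs through a grid of
density $R^3$. For $i\notin\cA$, use the coordinate $\xi_i$, which runs through
a grid of density $R^4$. The condition $s_i\ge0$ reads $\xi_i\cdot u_i\le0$ if
$i\in\cT$, and it disappears in the limit if $i\notin\cT$.

All these grids have mesh tending to $0$, whatever the slopes of the sides.
Thus $R^kW$ is a Riemann sum. Since \eqref{eq:norm} is a norm, its terms are
dominated by a fixed exponentially decaying function of the coordinates. In
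the limit, each $y_i$ contributes
$\int_0^\infty e^{-\lambda_iy}dy=1/\lambda_i$, and $R^kW\to D_K$. With
\eqref{eq:exact}, this proves \eqref{eq:polygon}.

If the slopes are rational, Lemma~\ref{lem:expansion} gives
\eqref{eq:rational}. Let $a_i$ be the primitive vector of direction $\theta_i$.
By Lemma~\ref{lem:zeta}(ii), the constants are
\begin{equation}\label{eq:Calpha}
 C_K=D_K(2\pi)^{2\chi(0)}e^{-2\chi'(0)},\qquad
 \alpha_K=-\frac{k+2\chi(0)}3
 =\frac{2-k}3-\frac1{18}\sum_{i\in\cA}\frac{\lambda_i}{|a_i|^2g(\theta_i)} .
\end{equation}

Now let $K=[-1,1]^2$. The gauge $g$ is linear on each quadrant and, being
unique, has the symmetries of $K$. So $g(x)=\gamma(|x_1|+|x_2|)$ and
$\Phi(g)=8\gamma+4\kappa\gamma^{-2}$. It follows that $\gamma=\kappa^{1/3}$,
$c(K)=12\gamma$, $k=4$ and $\lambda_i=2\gamma$. In the basis $(e_i,e_{i+1})$ we
have
$\Sigma_i=\gamma^{-1}\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$.
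Hence
\[
 D_K=\frac1{(2\gamma)^4}\Big(\frac\gamma{2\pi\sqrt3}\Big)^4
 \int_{\R^4}\exp\Big(-\frac\gamma6\sum_i(4t_i^2+2t_it_{i+1})\Big)dt
 =\frac1{128\sqrt3\,(2\pi)^2\gamma^2},
\]
because the quadratic form in the sum has eigenvalues $6,4,2,4$. Finally,
$\chi(s)=4\gamma^{-s}\zeta(s-1)$, so $\chi(0)=-\frac13$ and
$\chi'(0)=4\zeta'(-1)+\frac13\log\gamma$. Substituting in \eqref{eq:Calpha}
gives \eqref{eq:square} and completes the proof of
Theorem~\ref{thm:polygon}. \qed

\subsection{General containers}

By \eqref{eq:exact}, we must estimate $\log W$. Each $\omega$ corresponds to
$O(n^2)$ polygons in $nK$, so $W\ll n^2$.

\medskip\noindent\emph{The lower bound.}
Let $M\le R^{1/2}$ be an integer tending to infinity. Put $\delta=2\pi/M$ and
$\theta_j=j\delta$, and let $\cC_j$ be the sector $[\theta_j,\theta_{j+1})$.
Write $u_j=u_{\theta_j}$, and let $q_j$ be the minimum $q$ attached to $\cC_j$.
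Set
\[
 z_j=\frac{\log n}{q_j\sqrt\delta},\qquad\text{so that}\qquad
 \log n\ll z_j\ll\sqrt M\log n .
\]
The error in \eqref{eq:mean} for the sector $\cC_j$ is $O(z_j\sigma)$.

Few of these errors are large. If $q_j\le t$, some lattice vector $v\ne0$ has
$|v|\le t$ and $|v\cdot u_j|\le t\delta$. A given $v$ satisfies this for
$O(t/|v|)$ indices $j$. Summing over $v$ gives $\#\{j:q_j\le t\}\ll t^2$. Hence
$\sum_jq_j^{-2}\ll\log M$ and $\sum_jz_j^2\ll M\log^3n$.

Fix a small $\epsilon>0$ and put
$w_j=\epsilon^{-1}\sum_i(1+\epsilon)^{-|i-j|}z_i$, where $|i-j|$ is the cyclic
distance. Then $z_j\le\epsilon w_j$ and $|w_{j+1}-w_j|\le\epsilon w_j$. By
Young's inequality,
\begin{equation}\label{eq:w}
 \max_jw_j\ll_\epsilon\sqrt M\log n,\qquad\sum_jw_j^2\ll_\epsilon M\log^3n .
\end{equation}
Let $p_j$ be a lattice point nearest to $nx(\theta_j)-w_j\sigma\delta\,u_j$. We
have $|u_j|_{\cC_j}=1/\delta$ and $|u_{j+1}-u_j|_{\cC_j}\ll\delta$. So, for
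large $n$, \eqref{eq:mean} gives
\[
 |p_{j+1}-p_j-\EE X_{\cC_j}|_{\cC_j}
 \ll\sigma\big(z_j+|w_{j+1}-w_j|+\delta^2w_j+1\big)\ll\epsilon w_j\sigma .
\]
Here and in the next two displays, the implied constants do not depend on
$\epsilon$.

Apply Lemma~\ref{lem:llt}(iii) in each sector, with $w$ a large constant
multiple of $\epsilon w_j$. This is allowed by \eqref{eq:w}. The sectors are
independent, so with probability at least $\exp(-O(\sum_jw_j^2))$ the following
holds for all $j$: we have $X_{\cC_j}=p_{j+1}-p_j$, and
\[
 \big|X_{[\theta_j,\theta)}-n\big(x(\theta)-x(\theta_j)\big)\big|_{\cC_j}
 \ll\epsilon w_j\sigma\qquad(\theta_j\le\theta<\theta_{j+1}).
\]
On this event the chains close up into a polygon $P$ through the points $p_j$.
For $\theta$ in the above range,
$h_P(\theta)=(p_j+X_{[\theta_j,\theta)})\cdot u_\theta$, and every vector $y$
satisfies $|y\cdot u_\theta|\le2\delta|y|_{\cC_j}$. Therefore
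\[
 nh_{K_0}(\theta)-h_P(\theta)
 =w_j\sigma\delta\,\big(\cos(\theta-\theta_j)+O(\epsilon)\big).
\]
If $\epsilon$ is small enough, this lies in $[0,2w_j\sigma\delta]$. Thus
$P\subset nK_0\subset nK$. Since $h_K=h_{K_0}$ on the support of $\lambda$, and
$\beta\sigma\delta\asymp RM^{-3/2}$, the definition \eqref{eq:link} of $W$
yields
\begin{equation}\label{eq:lower}
 -\log W\le O\Big(M\log^3n+RM^{-3/2}\sum_jw_j\,
 \lambda\big([\theta_j,\theta_{j+1})\big)\Big).
\end{equation}
The last sum is $O(\sqrt M\log n)$ by \eqref{eq:w}. The choice
$M=\lfloor R^{1/2}/\log n\rfloor$ proves Theorem~\ref{thm:body}(i).

If $K$ is elliptic, then $(2\kappa/r_K)^{1/3}$ is a gauge, and it minimizes the
integrand $gr_K+\kappa g^{-2}$ of $\Phi$ pointwise. So it equals $g$, and
$\lambda$ has a positive continuous density. By \eqref{eq:w} and the
Cauchy--Schwarz inequality, the sum in \eqref{eq:lower} is then
$O(\log^{3/2}n)$. The choice $M=\lfloor R^{2/5}\rfloor$ gives
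$-\log W\le O(n^{2/15}\log^3n)$.

\medskip\noindent\emph{The upper bound for elliptic bodies.}
Keep $M=\lfloor R^{2/5}\rfloor$. Choose smooth functions $0\le\psi_j\le1$
supported in $(\theta_j,\theta_{j+1})$, equal to $1$ on its middle third, with
$|\psi_j''|\ll\delta^{-2}$. The variables
$U_j=\sum_v\omega(v)|v|\psi_j(\arg v)$ are independent. Put
$\bar U_j=n\int\psi_j\,dS_K$. If $\omega=\omega_P$ with $P\subset nK$, then
\[
 |\bar U_j-U_j|=\Big|\int(nh_K-h_P)(\psi_j''+\psi_j)\,d\theta\Big|
 \ll\delta^{-2}\int_{\theta_j}^{\theta_{j+1}}(nh_K-h_P)\,d\lambda .
\]
We used that $nh_K-h_P\ge0$ and that the density of $\lambda$ is bounded below.
Since $\beta\delta^2\sigma\asymp1$, there is $c>0$ such that
\[
 W\ll n^2\prod_j\EE\exp\big(-c|U_j-\bar U_j|/\sigma\big).
\]
Lemma~\ref{lem:moments}, applied to the middle third, gives
$\operatorname{Var}U_j\gg\sigma^2$. As in \eqref{eq:third}, the third absolute
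moments of the centred summands of $U_j$ add up to $O(R^3\nu)=o(\sigma^3)$. By
the Berry--Esseen theorem, $\PP[|U_j-\bar U_j|\le c'\sigma]\le\frac12$ for a
small constant $c'>0$. Each of the $M$ factors is thus at most
$\frac12(1+e^{-cc'})<1$, and $-\log W\gg n^{2/15}$. This completes the proof of
Theorem~\ref{thm:body}. \qed

\subsection{The Riemann Hypothesis}\label{ssec:rh}

Under the Riemann Hypothesis, \eqref{eq:H} follows from
Theorem~\ref{thm:body}(i) and Lemma~\ref{lem:Z}.

For the converse we argue as in \cite[Section~3.2]{BE}. Assume \eqref{eq:H} for
the square. Theorem~\ref{thm:body}(i) gives
$J_K(\beta)=O(\beta^{-1/2-\epsilon})$ for all $\epsilon>0$. For $\Re s>2$,
termwise integration shows that
$F(s)=\int_0^\infty\log Z(\beta)\,\beta^{s-1}d\beta$. Hence
\[
 F(s)-\frac{\kappa\int g^{-2}d\theta}{s-2}
 =\int_0^1J_K(\beta)\beta^{s-1}d\beta+\int_1^\infty\log Z(\beta)\,\beta^{s-1}d\beta ,
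\]
and the right-hand side is holomorphic for $\Re s>\frac12$. But
$F(s)=4\gamma^{-s}\Gamma(s)\zeta(s+1)\zeta(s-1)/\zeta(s)$, and this numerator
has no zero in $0<\Re s<1$. So $\zeta$ has no zero with $\frac12<\Re s<1$,
which proves Theorem~\ref{thm:rh}. \qed

\section{Comments}

\subsection{Other polygons}

For a polygon, $g$ is determined by the $m$ numbers $g_i=g(\theta_i)$. If the
sides have lengths $l_i$, these numbers minimize
\[
 \sum_il_ig_i+\kappa\sum_i\frac{\sin(\theta_{i+1}-\theta_i)}{g_ig_{i+1}}
\]
under the linear constraints $\lambda_i\ge0$. So \eqref{eq:D} and
\eqref{eq:Calpha} can be evaluated in any given case. The triangle with
vertices $(0,0)$, $(1,0)$, $(0,1)$ has $\alpha_K=-5/6$. The rectangle
$[0,a]\times[0,b]$ has $g(x)$ proportional to $b|x_1|+a|x_2|$, whence
\[
 \alpha_K=-\frac23-\frac29\Big(\frac ab+\frac ba\Big).
\]
The power of $n$ thus varies continuously with the shape of the box, and it can
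be irrational.

The terms of \eqref{eq:Wpoly} are proportional to the number of polygons with
given points $p_i$. The proof in Section~\ref{ssec:first} therefore also
describes a uniformly random polygon in $nK$. Its distances to the sides
$i\in\cA$, divided by $n^{1/3}$, converge in law to independent exponential
variables with rates $\lambda_i$.

\subsection{The disc}

For the unit disc, $c(K)=6\pi(\kappa/4)^{1/3}$ and
$\chi(s)=4(2\kappa)^{-s/3}\zeta(s/2)L(s/2)$, where $L$ is the Dirichlet series
of the non-trivial character modulo $4$. Here $J_K$ is a true second term, in
the sense that $J_K(n^{-1/3})$ is not $O(n^{1/6-\epsilon})$ for any
$\epsilon>0$. Otherwise the argument of Section~\ref{ssec:rh} would force
$\chi$ to vanish at the first zero $\rho=\frac12+i\,14.13\ldots$ of $\zeta$.
But $\rho/2$ is off the critical line, and neither $\zeta$ nor $L$ has such a
zero at that height \cite{Ti,Ru}.

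Theorem~\ref{thm:body}(ii) shows that no formula of the type
\eqref{eq:polygon} holds for the disc. We do not obtain an asymptotic
equivalent in this case. We expect $n^{-2/15}E_K(n)$ to converge, but have not
proved it.

\appendix
\section{The zeta function of a gauge}

\begin{lemma}\label{lem:zeta}
Let $g$ be a gauge and $f$ a difference of convex homogeneous functions.
\begin{enumerate}[(i)]
\item The function $\chi_f(s)-(s-2)^{-1}\int fg^{-3}d\theta$ extends
holomorphically to $\Re s>0$. It is $O_\epsilon((1+|s|)^2)$ for
$\epsilon\le\Re s\le3$.
\item Suppose that $\lambda_g=\sum_i\lambda_i\delta_{\theta_i}$ is a finite
sum, where $\theta_i$ is the direction of a primitive vector $a_i$. Then
$\Gamma(s)\chi(s)$ is meromorphic for $\Re s>-1$, with at most simple poles at
$0$ and $2$ and no others. It is $O(e^{-\pi|\Im s|/4})$ for
$-\frac12\le\Re s\le3$ and $|\Im s|\ge1$. Moreover,
\[
 \chi(0)=-1+\frac1{12}\sum_i\frac{\lambda_i}{|a_i|^2g(\theta_i)} .
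\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $[-\frac12,\frac12]$, write the evaluation at $0$ as $A+\Delta$, where
$A$ is the average. Then $\Delta\phi$ is the integral of $\phi'$ against a
bounded kernel, and also the integral of $\phi''$ against a bounded kernel. In
two variables, the evaluation minus the average is
$\Delta\otimes A+A\otimes\Delta+\Delta\otimes\Delta$. So, on the closed unit
square $\square_v$ centred at $v$,
\[
 \Big|G(v)-\int_{\square_v}G\Big|\ll\int_{\square_v}|D^2G| .
\]
By mollification, this holds for every continuous $G$ whose second derivatives
are measures.

Take $G_s(x)=\psi(|x|)f(x)g(x)^{-s-1}$, where $\psi$ is smooth, vanishes on
$[0,\frac12]$ and equals $1$ on $[1,\infty)$. The functions $f$ and $g$ are
Lipschitz, and their Hessians have mass $O(t)$ on the annulus
$t\le|x|\le2t$. So $D^2G_s$ has mass $O((1+|s|)^2t^{-\Re s})$ on that annulus.
The series $\sum_v(G_s(v)-\int_{\square_v}G_s)$ is therefore holomorphic for
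$\Re s>0$ and obeys the stated bound. For $\Re s>2$ it equals
$\chi_f(s)-\int_{\R^2}G_s$, and
\[
 \int_{\R^2}G_s=\Big(\frac1{s-2}+\int_{1/2}^1\psi(t)t^{1-s}dt\Big)
 \int_0^{2\pi}fg^{-s-1}d\theta .
\]
This proves (i).

(ii) Add directions with $\lambda_i=0$ so that the cyclic list
$a_1,\dots,a_m$ satisfies $\det(a_i,a_{i+1})=1$. Then $a_{i-1}+a_{i+1}=d_ia_i$
with $\sum_id_i=3m-12$ \cite[\S2.5]{Fu}. Put $\gamma_i=g(a_i)$. As $g$ is
linear on each of the cones spanned by $a_i$ and $a_{i+1}$,
\[
 \Theta(t):=\sum_{v\ne0}e^{-tg(v)}
 =\sum_i\frac1{e^{t\gamma_i}-1}\Big(1+\frac1{e^{t\gamma_{i+1}}-1}\Big).
\]
Near $0$, the terms in $1/t$ cancel in the cyclic sum, and
\[
 \Theta(t)=\frac1{t^2}\sum_i\frac1{\gamma_i\gamma_{i+1}}+\Theta_0+O(t),\qquad
 \Theta_0=\frac1{12}\sum_i\frac{\gamma_{i-1}+\gamma_{i+1}}{\gamma_i}-\frac m4 .
\]
For $\Re s>2$ we have $\Gamma(s)\chi(s)=\int_0^\infty\Theta(t)t^{s-1}dt$.
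Following \cite{BB}, rotate the ray of integration to $\arg t=\pm\pi/4$,
according to the sign of $\Im s$. Subtracting the first two terms of the
expansion on $|t|\le1$ then gives the continuation, the bound, and
$\chi(0)=\Theta_0$.

Finally, the gradient of $g$ jumps by $-\lambda_iu_{\theta_i}$ across the ray
through $a_i$. Pairing this jump with $a_{i+1}$ gives
$\gamma_{i-1}+\gamma_{i+1}-d_i\gamma_i=\lambda_i/|a_i|$. Since
$\gamma_i=|a_i|g(\theta_i)$ and $\sum_id_i=3m-12$, the value of $\chi(0)$
follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba95} I.~B\'ar\'any, The limit shape of convex lattice polygons,
\emph{Discrete Comput. Geom.} 13 (1995), 279--295.

\bibitem{Ba97} I.~B\'ar\'any, Affine perimeter and limit shape,
\emph{J. Reine Angew. Math.} 484 (1997), 71--84.

\bibitem{BB} O.~Bodini and T.~Buffi\`ere, The asymptotic number of zonotopes,
arXiv:2610.39900 (2026).

\bibitem{BDJM} O.~Bodini, P.~Duchon, A.~Jacquot and L.~Mutafchiev, Asymptotic
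analysis and random sampling of digitally convex polyominoes, in
\emph{Discrete Geometry for Computer Imagery}, Springer, 2013.

\bibitem{BZ} L.~V.~Bogachev and S.~M.~Zarbaliev, Universality of the limit
shape of convex lattice polygonal lines, \emph{Ann. Probab.} 39 (2011),
2271--2317.

\bibitem{BE} J.~Bureaux and N.~Enriquez, On the number of lattice convex
chains, \emph{Discrete Analysis} 2016:19.

\bibitem{Fu} W.~Fulton, \emph{Introduction to Toric Varieties}, Princeton
University Press, 1993.

\bibitem{HCS} H.~J.~Hilhorst, P.~Calka and G.~Schehr, Sylvester's question and
the random acceleration process, \emph{J. Stat. Mech.} (2008), P10010.

\bibitem{Mo} L.~Morin, Probability that $n$ points are in convex position in a
general convex polygon: asymptotic results, preprint (2024).

\bibitem{Pe} C.~M.~Petty, Geominimal surface area, \emph{Geom. Dedicata} 3
(1974), 77--97.

\bibitem{Ru} R.~Rumely, Numerical computations concerning the ERH,
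\emph{Math. Comp.} 61 (1993), 415--440.

\bibitem{Si} Ya.~G.~Sinai, A probabilistic approach to the analysis of the
statistics of convex polygonal lines, \emph{Funct. Anal. Appl.} 28 (1994),
108--113.

\bibitem{Ti} E.~C.~Titchmarsh, \emph{The Theory of the Riemann Zeta-Function},
2nd ed., Oxford University Press, 1986.

\bibitem{Ve} A.~M.~Vershik, The limit shape of convex lattice polygons and
related topics, \emph{Funct. Anal. Appl.} 28 (1994), 13--20.

\bibitem{VZ} A.~Vershik and O.~Zeitouni, Large deviations in the geometry of
convex lattice polygons, \emph{Israel J. Math.} 109 (1999), 13--27.

\end{thebibliography}
\end{document}
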